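\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\T}{\mathcal T}
\newcommand{\calR}{\mathcal R}
\newcommand{\calB}{\mathcal B}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Oh}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{statement}[lemma]{Statement}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\title[Digit sums of factorials and holonomic sequences]{Digit sums of factorials and holonomic sequences: The exponent of growth}
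\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every base, the number of non-zero digits of $n!$ is shown to be $n^{1+o(1)}$ for almost all $n$. The best lower bound known before had order $\log n\log\log\log n$. The same result holds for every integer hypergeometric sequence which is not a rational function times an exponential, and for a large class of recurrences of higher order. Examples are the Catalan, Ap\'ery, Motzkin, Schr\"oder and Delannoy numbers.

The number of non-zero digits may be replaced by the minimal weight of a signed expansion, or by the output sum of a transducer satisfying a condition on its cycles. The proof rests on a variant of the Siegel--Shidlovskii method in which the shift takes the place of the derivative.
\end{abstract}

\maketitle

\section{Introduction}

The digits of a typical integer are well understood. Delange~\cite{Delange} determined the mean of the $q$-ary sum of digits $s_q$. Heuberger, Kropf and Prodinger~\cite{HKP} obtained mean, variance and limit law for the output sum of an arbitrary transducer. For sums of digits, a Gaussian law persists along polynomial sequences, see Bassily and K\'atai~\cite{BK}.

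One expects the terms of the classical combinatorial sequences to have equally typical digits. In particular, $s_q(n!)$ is conjectured to have order $n\log n$ (cf.~\cite{Radcliffe}). These sequences are far sparser than polynomial ones, and the lower bounds in the literature are exponentially smaller than the conjectured size.
\begin{itemize}
\item Luca~\cite{Luca} proved $s_q(n!)\gg\log n$, and Sanna~\cite{Sanna} improved this to $s_q(n!)\gg\log n\log\log\log n$. Both bounds hold for all large $n$.
\item Luca and Shparlinski bounded the number of non-zero digits from below, for almost all $n$, for central binomial coefficients and Catalan numbers~\cite{LS11}. In~\cite{LS10}, they treated recurrences of first and second order, including those of the Ap\'ery, Delannoy, Motzkin and Schr\"oder numbers. Further sequences are considered in~\cite{CLRZ,KL}. All these bounds have size $(\log n)^{\Oh(1)}$.
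\end{itemize}
We are not aware of an earlier bound of the form $n^c$ with $c>0$ for any of the sequences just named, even for infinitely many $n$.

In this article, we determine the correct exponent. Our results are as follows.
\begin{itemize}
\item Consider a non-zero solution of a linear recurrence with rational function coefficients which is irreducible along every arithmetic progression and has a true singularity. For almost all $n$, its $n$-th term has $n^{\theta-o(1)}$ non-zero digits among the leading $n^\theta$ digits, for any fixed $0<\theta\le1$ (Theorem~\ref{thm:weight}).
\item The hypotheses hold for all non-degenerate integer hypergeometric sequences, and for the second order sequences named above (Theorem~\ref{thm:admissible}).
\item Along such integer sequences, the output sum of a thin transducer is $n^{1+o(1)}$ for almost all $n$ (Theorem~\ref{thm:transducer}). For instance, for every $\eps>0$,
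\[
 s_q(n!)\ge n^{1-\eps}\qquad\text{for almost all }n.
\]
\end{itemize}
We do not obtain the exact order of magnitude, a limit law, or a bound for every $n$. Recurrences with constant coefficients have no singularity and are not covered; for these, see Stewart~\cite{Stewart}.

As in~\cite{LS10}, the starting point is that the recurrence links the digits of neighbouring terms. Long runs of zeros in many such terms yield very good simultaneous rational approximations. We show that, for most $n$ in a long interval, all these approximations come from one subspace which does not depend on $n$. This step borrows two ideas from transcendence theory (cf.~\cite{Shidlovskii}): Siegel's construction of an auxiliary form by the pigeonhole principle, and Shidlovskii's use of its derivatives, which we replace by shifts. On the other hand, the singularity introduces primes which do depend on $n$. Comparing the two facts by means of Schmidt's heights of subspaces~\cite{Schmidt} shows that runs of zeros cannot be too frequent on a given scale. Finally, we iterate over the scales.

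The theorems are stated in Section~\ref{sec:results} and proved in Sections~\ref{sec:weight} to~\ref{sec:transducer}.

\section{Results}\label{sec:results}

We first describe the class of recurrences. The lower bound, criteria for its hypotheses and the application to transducers follow.

\subsection{Notions}

The base $q\ge2$ is fixed. A property holds for \emph{almost all} $n$ if the exceptions have natural density $0$. The \emph{weight} $\wt(x)$ of a real number $x$ is the least number of summands in a representation $x=\sum_i\pm q^{k_i}$ with $k_i\in\Z$. It is $\infty$ if there is no such representation. For an integer $x\ge0$, we have $s_q(x)\ge\wt(x)$, and $x$ has at least $\wt(x)/(q-1)$ non-zero digits.

We write recurrences as systems
\begin{equation}\label{eq:system}
 \boldsymbol y(n+1)=A(n)\boldsymbol y(n),\qquad A\in\GL_d(\Q(\tau)).
\end{equation}
Solutions are considered for large $n$ only, where $A(n)$ is defined and invertible. For $m\ge0$, put
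\[
 A_m(\tau)=A(\tau+m-1)\cdots A(\tau),\qquad A_{-m}(\tau)=A_m(\tau-m)^{-1}.
\]
The shift acts on row vectors of rational functions by $(\sigma c)(\tau)=c(\tau+1)A(\tau)$.

\begin{definition}
The system~\eqref{eq:system} is \emph{irreducible} if $\Qbar(\tau)^{1\times d}$ has no proper non-zero $\sigma$-stable subspace. It is \emph{strongly irreducible} if the same holds for every $\sigma^m$, $m\ge1$.

It is \emph{singular} if there is a $\xi\in\Qbar$ such that $A_{2a+1}(\tau-a)^{-1}$ has a pole at $\xi$ for all large integers $a$.

A real sequence is \emph{admissible} if it is a coordinate of a non-zero real solution of a strongly irreducible, singular system.
\end{definition}

Thus a singular system has a singularity which is not cancelled by its integer translates; compare van Hoeij's finite singularities~\cite{vanHoeij}. For $d=1$, strong irreducibility is automatic. The factorial corresponds to $A(\tau)=\tau+1$ and $\xi=-1$.

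\subsection{Weight}

The main theorem needs only the leading digits of the terms.

\begin{theorem}\label{thm:weight}
Let $(y_n)$ be admissible, $0<\theta\le1$ and $\eps>0$. For almost all $n$, every real number $x$ with
\[
 |x-y_n|\le \exp(-n^{\theta})\,|y_n|
\]
satisfies $\wt(x)\ge n^{\theta-\eps}$. In particular, $\wt(y_n)\ge n^{1-\eps}$ for almost all $n$.
\end{theorem}

The proof occupies Section~\ref{sec:weight}. Truncating the expansion of $y_n$ shows that the exponent $\theta$ is best possible.

\begin{example}
The number of derangements of $n$ objects differs from $n!/e$ by less than $1$. As $(n!/e)$ is admissible, this number has weight $n^{1+o(1)}$ for almost all $n$.
\end{example}

\subsection{Admissible Sequences}

The following criteria are proved in Section~\ref{sec:admissible}.

\begin{theorem}\label{thm:admissible}
\leavevmode
\begin{enumerate}
\item Let $(u_n)$ be a sequence of non-zero integers such that $u_{n+1}/u_n$ is a rational function of $n$. Then $(u_n)$ is admissible unless $u_n=F(n)\rho^n$ for large $n$, with $F\in\Q(\tau)$ and $\rho\in\Q$.
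\item An irreducible system with $d\ge2$ is singular if $\lim_{\tau\to\infty}A(\tau)$ exists and is invertible.
\item Let $p_j(\tau)=a_j\tau^k+b_j\tau^{k-1}+\cdots\in\Q[\tau]$ for $j=0,1,2$, with $a_0a_2\ne0$. Assume that all zeros of $p_0p_2$ are integers, that the two roots $\rho$ of $\sum_ja_j\rho^j=0$ have different moduli, and that
\begin{equation}\label{eq:exponent}
 \frac{b_2\rho^2+b_1\rho+b_0}{2a_2\rho^2+a_1\rho}\notin\Z
\end{equation}
for both of them. Then every real solution of
\[
 p_2(n)u_{n+1}+p_1(n)u_n+p_0(n)u_{n-1}=0
\]
which is not eventually zero is admissible.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex:classical}
The first part covers $n!$, $\binom{2n}{n}$ and the Catalan numbers. The third part covers the following sequences. The last column gives the quotient in~\eqref{eq:exponent}, which is the same for both roots.
\[
\begin{array}{l|l|l|l|c}
 &p_2(n)&-p_1(n)&p_0(n)&\\\hline
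\text{Ap\'ery}&(n+1)^3&34n^3+51n^2+27n+5&n^3&3/2\\
\text{Motzkin}&n+3&2n+3&-3n&3/2\\
\text{Schr\"oder}&n+2&6n+3&n-1&3/2\\
\text{central Delannoy}&n+1&6n+3&n&1/2
\end{array}
\]
\end{example}

\subsection{Output Sum of Transducers}

Let $\T$ be a complete, deterministic, subsequential transducer with input alphabet $\{0,\dots,q-1\}$, as in~\cite{HKP}. Write $\T(m)$ for the sum of its output on the $q$-ary expansion of $m$. We call $\T$ \emph{thin} if all outputs are non-negative and if, in the digraph of transitions with output $0$, every strongly connected component is a single cycle or a single state without a loop.

The sum of digits, the Hamming weight, the number of digit changes and the weight of the non-adjacent form~\cite[Figure~1]{HKP} are all computed by thin transducers.

\begin{theorem}\label{thm:transducer}
Let $\T$ be thin, $(u_n)$ an admissible sequence of integers and $\eps>0$. Then $\T(|u_n|)\ge n^{1-\eps}$ for almost all $n$, while $\T(|u_n|)=\Oh(n\log n)$. In particular,
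\[
 \frac1N\sum_{n<N}\T(|u_n|)=N^{1+o(1)}.
\]
\end{theorem}

This is deduced from Theorem~\ref{thm:weight} in Section~\ref{sec:transducer}.

\begin{corollary}
For each sequence in Example~\ref{ex:classical} and each base, the sum of digits and the number of non-zero digits of the $n$-th term are $n^{1+o(1)}$ for almost all $n$.
\end{corollary}

\section{Weight --- Proof of Theorem~\ref{thm:weight}}\label{sec:weight}

After fixing the notation in Section~\ref{sec:parameters}, we construct the constant subspaces in Section~\ref{sec:constant}. Section~\ref{sec:primes} collects two arithmetic properties of the system. These ingredients give the estimate on one scale in Section~\ref{sec:one-scale}, which is iterated in Section~\ref{sec:iteration}. Up to the very last step, the system is only assumed to be irreducible and singular.

\subsection{Parameters and Heights}\label{sec:parameters}

We write $|\cdot|$ for the maximum norm and for the associated matrix norm. Choose a non-zero $f\in\Z[\tau]$ such that $fA$ and $fA^{-1}$ have entries in $\Z[\tau]$. There is an integer $\gamma\ge1$ such that
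\[
 1\le|f(n)|\le N^\gamma,\qquad |f(n)A(n)^{\pm1}|\le N^\gamma
\]
for large $N$ and all integers $n\in[N/2,4N]$. In this range, the norm and the least common denominator of $A_m(n)$ are at most $N^{\gamma|m|}$. Put $\Lambda=10\gamma$.

The remaining parameters are chosen in the following order: small numbers $\eps,\eta>0$; an integer $Q$; a large integer $E$ divisible by $8$; a large integer $R_0$; and finally $N\to\infty$. We put $K=QE$. A \emph{scale} is an integer $h$ divisible by $8$ with $N^\eps\le h\le N^{1-\eps}$. For a given scale, let
\[
 \lambda=N^h,\qquad \omega=\lceil\log_q\lambda\rceil,\qquad\beta=q^\omega,\qquad R=R_0h.
\]
All $\Oh$-constants may depend on $A$, $q$, $\eps$ and $K$, but \emph{not on $R_0$}. The symbol $o(1)$ refers to $N\to\infty$ with the earlier parameters fixed, uniformly in $h$. Note that $\lambda\le\beta=\lambda^{1+o(1)}$, and that $2^R$ and $N^{\Oh(1)}$ are $\lambda^{o(1)}$. Throughout, $\calR$ is an interval of $R$ consecutive integers in $[N,3N]$.

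Volumes, balls and quotient spaces refer to the Euclidean norm. The \emph{height} $H(Y)$ of a subspace $Y\subseteq\Q^M$ is the covolume of $Y\cap\Z^M$, with $H(0)=1$. We use three standard facts (cf.~\cite{Cassels,Schmidt}), in which the constants depend only on $M$.
\begin{itemize}
\item[(H1)] The lattice $Y^\perp\cap\Z^M$ has covolume $H(Y)$ and successive minima $\Oh(H(Y))$. So a ball of radius $\varrho\ge H(Y)$ contains $\Oh(\varrho^{M-\dim Y}/H(Y))$ of its points.
\item[(H2)] The orthogonal projection of $\Z^M$ to $Y$ is a lattice of covolume $1/H(Y)$ generated by vectors of length at most $1$. So a ball of radius $\varrho\ge1$ contains $\Oh(\varrho^{\dim Y}H(Y))$ of its points.
\item[(H3)] For $Y'\subseteq Y$, the image of $Y\cap\Z^M$ in $Y/Y'$ has covolume $H(Y)/H(Y')$.
\end{itemize}

\subsection{Constant Subspaces}\label{sec:constant}

Put
\[
 D_h(\tau)=\prod_{|m|\le h/4}f(\tau+m),\qquad B_t(\tau)=D_h(\tau+th)A_{th}(\tau)\quad(0\le t\le K).
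\]
We have $|D_h(n)|\le\lambda^\gamma$. A \emph{cell} is a pair of integers $i=(t_i,\kappa_i)$ with $0\le t_i\le K$ and $|\kappa_i|\le2\Lambda K$. We call $t_i$ its \emph{row} and $\kappa_i$ its \emph{column}, and put $\alpha_i=\beta^{\kappa_i}$.

Fix a non-empty set $I$ of cells, and let $M=d|I|$ and $\alpha=(\alpha_i)\in\Q^I$. For $J\subseteq I$, a subscript $J$ denotes projection to the coordinates in $J$. For a subspace $Y\subseteq\Q^J$, define
\[
 Y(n)=\bigl\{(B_{t_i}(n)z_i)_{i\in J}: (z_i)_{i\in J}\in Y\otimes\Q^d\bigr\}\subseteq(\Q^d)^J .
\]
This space has dimension $d\dim Y$. We write $V=\Q\alpha$.

An \emph{approximation at $n$} is a vector $m=(m_i)\in(\Z^d)^I=\Z^M$ such that, for some $x\in\R^d$,
\begin{equation}\label{eq:approximation}
 |m_i-\alpha_iB_{t_i}(n)x|\le\lambda^{-1}\qquad\text{for all }i\in I.
\end{equation}

The aim of this subsection is the following lemma.

\begin{lemma}\label{lem:constant}
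There is a subspace $W$ with $V\subseteq W\subseteq\Q^I$ and $H(W)\le\lambda^{\Oh(1)}$ such that all but $\Oh(h)$ integers $n\in\calR$ have the following properties.
\begin{enumerate}
\item Every approximation at $n$ lies in $W(n)$.
\item For $\emptyset\ne J\subseteq I$, the image of $W(n)\cap\Z^M$ in $W_J(n)/V_J(n)$ has covolume
\begin{equation}\label{eq:cov}
 \cov_n(J)\le\lambda^{1/4-d(\dim W_J-1)/2}.
\end{equation}
\end{enumerate}
\end{lemma}

We need two preparations. Let $\sigma$ act componentwise on $I$-tuples of row vectors.

\begin{lemma}\label{lem:schur}
Every $\sigma$-stable $\Q(\tau)$-subspace of $\Q^I\otimes\Q(\tau)^{1\times d}$ has the form $U\otimes\Q(\tau)^{1\times d}$ with a subspace $U\subseteq\Q^I$.
\end{lemma}

\begin{proof}
An endomorphism of $\Q(\tau)^{1\times d}$ commuting with $\sigma$ is a matrix $\Phi$ with $\Phi(\tau+1)A(\tau)=A(\tau)\Phi(\tau)$. The coefficients of its characteristic polynomial are periodic, hence constant. So $\Phi$ has an eigenvalue in $\Qbar$. The corresponding eigenspace is $\sigma$-stable, and irreducibility shows that $\Phi$ is a rational scalar.

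The ambient space is thus a direct sum of copies of a simple difference module with endomorphism ring $\Q$. Each submodule is a sum of images of this simple module. Each such image is $u\otimes\Q(\tau)^{1\times d}$ for some $u\in\Q^I$.
\end{proof}

A \emph{form} is a tuple $P=(P_i)_{i\in I}$ of row vectors of $d$ polynomials. It \emph{annihilates} $Y\subseteq\Q^I$ if
\begin{equation}\label{eq:annihilate}
 \sum_{i\in I}y_iP_i(\tau)B_{t_i}(\tau)=0\qquad\text{for all }y\in Y.
\end{equation}
At a single point $\tau=n$, this equation says that $P(n)$ is orthogonal to $Y(n)$. Let $\calR^+$ be $\calR$ together with the next $M$ integers.

\begin{lemma}\label{lem:siegel}
For every $C_1$, there is an integer $T_0$, independent of $R_0$, such that the following holds with $T=T_0h$, provided that $R\ge2T$. Let $W'\subsetneq W\subseteq\Q^I$ have dimensions $w'$ and $w$ and heights at most $\lambda^{C_1}$. Assume that
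\begin{equation}\label{eq:large}
 H(W(n))/H(W'(n))\ge\lambda^{1/4-d(w-w')/2}
\end{equation}
for $T$ integers $n\in\calR$. Then there is an integer-valued form $P$ of degree less than $T$ which annihilates $W'$, does not annihilate $W$, and satisfies
\[
 \|P\|:=\max_{n\in\calR^+}\|\pi_{W(n)}P(n)\|_2\le\lambda^{1/2}.
\]
Here $\pi_{W(n)}$ is the orthogonal projection to $W(n)$.
\end{lemma}

\begin{proof}
Choose an integer $\chi\ge1$, independent of $T_0$ and $R_0$, such that the heights of $W(n)$ and $W'(n)$ are at most $\lambda^\chi$ on $\calR$. Let $n_0=\min\calR$. Consider the $\lambda^{\chi MT}$ forms whose entries are linear combinations of $\binom{\tau-n_0}{a}$, $0\le a<T$, with integer coefficients in $[0,\lambda^\chi)$. Their values on $\calR^+$ have length at most $\lambda^{\chi+o(1)}$.

After clearing denominators, the left-hand side of~\eqref{eq:annihilate} has degree less than some $T'=T+\Oh(h)$. We take $T_0$ so large that $T\le T'\le2T$. Let $\mathcal S$ be a set of $T$ integers satisfying~\eqref{eq:large}, and enlarge it to a set $\mathcal S'\subseteq\calR$ of $T'$ integers. We make three counts.

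First, $\|\cdot\|$ is a seminorm on the real forms of degree less than $T$, and its kernel has codimension at most $dwT'$. So our forms can be divided into at most
\[
 \lambda^{(\chi-1/2+o(1))dwT'}
\]
sets of diameter at most $\lambda^{1/2}$.

Second, the class of $P$ modulo forms annihilating $W'$ is determined by the vectors $\pi_{W'(n)}P(n)$, $n\in\mathcal S'$. By (H2), each of our sets meets at most
\[
 \prod_{n\in\mathcal S'}\lambda^{dw'/2+o(1)}H(W'(n))
\]
such classes.

Third, a form is determined by its values on $\mathcal S$. By (H1), a class modulo forms annihilating $W$ contains at most
\[
 \prod_{n\in\mathcal S}\lambda^{\chi(M-dw)+o(1)}/H(W(n))
\]
of our forms.

Divide $\lambda^{\chi MT}$ by the product of these three bounds. The logarithm of the quotient to base $\lambda$ is at least
\[
 \sum_{n\in\mathcal S}\Bigl(\frac{d(w-w')}2+\log_\lambda\frac{H(W(n))}{H(W'(n))}\Bigr)-\Oh(h)-o(T)\ge\frac T4-\Oh(h)-o(T).
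\]
The $\Oh$-constant does not depend on $T_0$, so this is positive for large $T_0$. Hence two of our forms lie in the same set and in the same class for $W'$, but in different classes for $W$. Their difference is the required form.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:constant}]
For an approximation $m$ at $n$, put $z_i=B_{t_i}(n)^{-1}m_i$. We regard $z=(z_i)$ as $d$ vectors in $\Q^I$, its \emph{components}. For $\calN\subseteq\calR$, let $W[\calN]$ be spanned by $\alpha$ and by the components arising from all approximations at all $n\in\calN$.

In~\eqref{eq:approximation}, we may reduce $x$ modulo a common denominator of the matrices $\alpha_iB_{t_i}(n)$, adjusting $m$ accordingly. This changes the components by multiples of $\alpha$ and achieves $|m|\le\lambda^{\Oh(1)}$. So $W=W[\calN]$ has height at most $\lambda^{C_1}$ with $C_1=\Oh(1)$. By Cramer's rule, we may assume the same for all the subspaces
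\[
 W'=\{y\in W: y_J\in V_J\},\qquad\emptyset\ne J\subseteq I.
\]
Take $T=\Oh(h)$ from Lemma~\ref{lem:siegel}. We may assume $R\ge2T$, as the assertion is void otherwise.

Suppose that, for some $J$ with $W'\ne W$, inequality~\eqref{eq:large} holds for $T$ integers in $\calR$. We claim that removing $\Oh(h)$ elements from $\calN$ decreases $\dim W[\calN]$.

Let $P$ be given by Lemma~\ref{lem:siegel}, and put $c=(P_iB_{t_i})_{i\in I}$. Let $m$ be an approximation at $n\in\calN$, and let $0\le a<M$. Define
\[
 m_i'=B_{t_i}(n+a)A_a(n)z_i=\frac{D_h(n+t_ih+a)}{D_h(n+t_ih)}\,A_a(n+t_ih)\,m_i .
\]
All but $\Oh(1)$ factors of the fraction cancel. So the matrices in front of the $m_i$ have norms and a common denominator of size $N^{\Oh(1)}$. The vector $m'$ lies in $W(n+a)$, at distance at most $N^{\Oh(1)}/\lambda$ from the real span of $V(n+a)$. As $P$ annihilates $V$, the scalar product of $P(n+a)$ and $m'$ has modulus at most $N^{\Oh(1)}\lambda^{-1/2}$. Its denominator is $N^{\Oh(1)}$, so it vanishes. In other words,
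\begin{equation}\label{eq:shifts}
 \sum_{i\in I}(\sigma^ac_i)(n)\,z_i=0\qquad(0\le a<M).
\end{equation}

The vectors $\sigma^ac$, $0\le a<M$, span a $\sigma$-stable space, because the ambient dimension is $M$. By Lemma~\ref{lem:schur}, this space is $U\otimes\Q(\tau)^{1\times d}$. By the choice of $P$, the space $U$ is orthogonal to $\alpha$ but not to $W$.

Take a non-zero minor of size $d\dim U$ of the vectors $\sigma^ac$. Its numerator has degree $\Oh(h)$, and we remove its zeros from $\calN$. For each remaining $n$, the values $(\sigma^ac)(n)$ span $U\otimes\Q^{1\times d}$. By~\eqref{eq:shifts}, all components of $z$ then lie in $W\cap U^\perp\subsetneq W$. This proves the claim.

Start with $\calN=\calR$ and apply the claim as long as possible, which is at most $|I|$ times. Let $W$ be the final space. The first assertion holds for all $n\in\calN$. For each $J$ with $W'\ne W$, discard the fewer than $T$ integers satisfying~\eqref{eq:large}. The natural isomorphism $W(n)/W'(n)\to W_J(n)/V_J(n)$ has norm at most $1$, and $w-w'=\dim W_J-1$. So~\eqref{eq:cov} follows from (H3). If $W'=W$, then $\dim W_J=1$ and~\eqref{eq:cov} is trivial.
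\end{proof}

\subsection{Primes and Denominators}\label{sec:primes}

The singularity is used only in the next lemma. For a given $n$, put $\Theta_t=B_{t+1}(n)B_t(n)^{-1}$ for $0\le t<K$.

\begin{lemma}\label{lem:primes}
There is a constant $c_0\in(0,1/2]$, depending only on $A$ and $\eps$, with the following property. Let $\Omega\le\lambda^{\Oh(1)}$ be a positive integer. For all but $\Oh(h)$ integers $n\in\calR$, there are sets $\calP_0,\dots,\calP_{K-1}$ of primes not dividing $\Omega$ such that
\begin{enumerate}
\item the product of the primes in $\calP_t$ is at least $\lambda^{c_0}$;
\item for $p\in\calP_t$, the matrix $\Theta_t^{-1}$ is not $p$-integral, while $\Theta_{t'}\in\GL_d(\Z_p)$ for all $t'\ne t$.
\end{enumerate}
In particular, these sets are disjoint.
\end{lemma}

\begin{proof}
We may assume $R\ge Kh$. Let $g\in\Z[\tau]$ be the primitive minimal polynomial of $\xi$, and let $e$ be its degree. Fix $a$ so large that $f(\xi+m)\ne0$ for all integers $|m|>a$ and that $A_{2a+1}(\tau-a)^{-1}$ has a pole at $\xi$. Some entry of this matrix has, in lowest terms, a denominator divisible by $g$. Hence $A_{2a+1}(\nu-a)^{-1}$ is not $p$-integral whenever $p$ is a large prime dividing $g(\nu)$.

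Multiply $\Omega$ by the absolute values of the resultants of $g(\tau)$ and $f(\tau+m)$ for $a<|m|\le2Kh$. They are non-zero, and we still have $\Omega\le\lambda^{\Oh(1)}$. Let $\calP_t$ consist of the primes $p>R$ which do not divide $\Omega$, but divide $g(\nu)$ for some integer
\begin{equation}\label{eq:nu}
 \nu\in[n+th+h/3,\;n+th+2h/3].
\end{equation}
For such $p$ and $\nu$, and $a<|m|\le2Kh$, the number $f(\nu+m)$ is a $p$-adic unit, and so $A(\nu+m)\in\GL_d(\Z_p)$. Thus all the $D_h(n+t'h)$ are units, and $\Theta_{t'}\in\GL_d(\Z_p)$ for $t'\neq t$. Moreover, $\Theta_t$ equals $A_{2a+1}(\nu-a)$ up to factors in $\GL_d(\Z_p)$. This proves the second assertion.

Let $l\sim h/3$ be the number of integers~\eqref{eq:nu}. The sum of $\log|g(\nu)|$ over them is $(1+o(1))el\log N$. Modulo powers of a prime, $g$ has at most $e$ roots for all but finitely many primes, and boundedly many for the others. So the primes $p\le R$ contribute at most
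\[
 el\log R+\Oh\Bigl(l+\frac{R\log N}{\log R}\Bigr)\le(1-\eps+o(1))el\log N
\]
to this sum. A prime $p>R$ divides at most $e$ of the values, so it contributes at most $e(e+1)\log N\le e(e+1)\eps^{-1}\log p$. Hence the distinct primes $p>R$ dividing one of the values have product at least $\lambda^{2c_0}$, where $c_0=\eps^2/(8(e+1))$.

It remains to remove the divisors of $\Omega$. As $n$ and $t$ vary, $\nu$ stays in an interval of length $2R$. There, a prime $p>R$ divides at most $2e$ values $g(\nu)$. Each $\nu$ occurs for at most $Kh$ integers $n$. So the logarithms of the removed primes, summed over $n\in\calR$ and $t$, add up to $\Oh(h\log\lambda)$. For all but $\Oh(h)$ integers $n$, they therefore add up to at most $c_0\log\lambda$.
\end{proof}

Next, we show that on most scales the denominators of a long product account for those of its partial products. Put
\begin{align*}
 \iota_m(n)&=\log\,[\Z^{1\times d}+\Z^{1\times d}A_m(n):\Z^{1\times d}],\\
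 \Delta_h(n)&=\sum_{t=0}^{K-1}\iota_h(n+th)-\iota_{Kh}(n).
\end{align*}

\begin{lemma}\label{lem:defect}
Let $\Gamma_t=\Z^{1\times d}A_{th}(n)$. For $0\le t_1<t_2\le K$,
\[
 \log\Bigl[\sum_{t_1\le t\le t_2}\Gamma_t:\Gamma_{t_1}+\Gamma_{t_2}\Bigr]\le\Delta_h(n).
\]
Moreover, there are only $\Oh(N)$ pairs $(n,h)$ such that $N\le n<2N$, the scale $h$ is a power of $K$, and $\Delta_h(n)>h\log N$.
\end{lemma}

\begin{proof}
Write $\iota(t,t')=\log[\Gamma_t+\Gamma_{t'}:\Gamma_t]$. Adding $\Gamma_{t'}$ to a lattice containing $\Gamma_t$ enlarges it by an index of at most $\exp\iota(t,t')$. So $\iota$ satisfies the triangle inequality, and the left-hand side is at most
\[
 \sum_{t_1\le t<t_2}\iota(t,t+1)-\iota(t_1,t_2)\le\sum_{0\le t<K}\iota(t,t+1)-\iota(0,K)=\Delta_h(n).
\]
In particular, $\Delta_h(n)\ge0$.

Let $\mu(h)\in[0,d\gamma]$ be the mean of $\iota_h(n)/(h\log N)$ over $N\le n<2N$. The mean of $\Delta_h(n)/(h\log N)$ is then $K(\mu(h)-\mu(Kh))+\Oh(h/N)$. Summed over the scales which are powers of $K$, this telescopes to $\Oh(1)$. Markov's inequality completes the proof.
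\end{proof}

\subsection{One Scale}\label{sec:one-scale}

A run of zeros below position $k$ means that $q^{-k}\boldsymbol y(n)$ is close to $\Z^d$. To obtain a notion which is stable under small changes of $n$, we replace $\Z^d$ by the lattice
\[
 L_h(n)=\sum_{|m|\le h/4}A_{-m}(n+m)\Z^d .
\]
We have $D_h(n)L_h(n)\subseteq\Z^d$. So distinct points of $L_h(n)$ are at least $\lambda^{-\gamma}$ apart.

\begin{definition}
A vector $y\in\R^d$ is \emph{empty at $(h,n)$} if $\dist(y,L_h(n))\le\lambda^{-2\gamma}$ in the maximum norm. It is \emph{porous at $(h,n)$} if
\begin{equation}\label{eq:nontrivial}
 \dist(y,L_h(n))>\lambda^{-3\gamma K}
\end{equation}
and if any $E$ consecutive integers in $[-2\Lambda K,2\Lambda K]$ include a $\kappa$ such that $\beta^\kappa y$ is empty at $(h,n)$.
\end{definition}

The essential point of the next lemma is that $Q=K/E$ does not grow with $K$.

\begin{lemma}\label{lem:porous}
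There is an integer $Q$, depending only on $A$, $\eps$ and $\eta$, such that the following holds for large $E$, large $N$ and every scale $h$. With at most $N/K^2$ exceptions, each $n\in[N,2N)$ with $\Delta_h(n)\le\log\lambda$ has this property: for every $x\in\R^d$, there are at most $\eta K$ indices $t\in\{0,\dots,K\}$ such that $A_{th}(n)x$ is porous at $(h,n+th)$.
\end{lemma}

\begin{proof}
Cover $[N,2N)$ by at most $2N/R$ intervals $\calR$. In each of them, apply Lemma~\ref{lem:constant} to every non-empty set $I$ of cells. Let $\Omega$ be the product of the absolute values of all non-zero coordinates of the primitive Pl\"ucker vectors of the resulting spaces $W$, and apply Lemma~\ref{lem:primes}. Altogether, there are $\Oh(N/R_0)$ exceptional integers. This is at most $N/K^2$ for large $R_0$.

Fix a non-exceptional $n$ with $\Delta_h(n)\le\log\lambda$, and abbreviate $B_t(n)$ to $B_t$. Suppose that, for some $x$, the set $\calZ$ of porous indices has more than $\eta K$ elements. Let $I$ consist of the cells $i=(t,\kappa)$ with $t\in\calZ$ for which $\beta^\kappa A_{th}(n)x$ is empty at $(h,n+th)$. Let $v_i$ be the nearest point of $L_h(n+th)$ to this vector. Then the vectors $m_i=D_h(n+t_ih)v_i$ form an approximation at $n$. So $m\in W(n)$, where $W$ is the space belonging to $I$.

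Two consecutive cells $j,j'$ of $I$ in the same row satisfy $0<\kappa_{j'}-\kappa_j\le E$. We call
\[
 \varphi(z)=z_{j'}-\beta^{\kappa_{j'}-\kappa_j}z_j
\]
an \emph{edge} of this row. Note that $\varphi(\alpha)=0$.

Each row $t\in\calZ$ has an edge $\varphi_t$, with both columns in $[-\Lambda K,\Lambda K]$, which does not vanish on $W$. To see this, take cells $i,i'$ in this row with $-E<\kappa_i\le0$ and $3\gamma K\le\kappa_{i'}<3\gamma K+E$. If all edges between them vanished on $W$, they would vanish on $m$, and $v_{i'}=\beta^{\kappa_{i'}-\kappa_i}v_i$. Then $A_{th}(n)x$ would be within $\beta^{-\kappa_{i'}}$ of the lattice point $\beta^{-\kappa_i}v_i$, contrary to~\eqref{eq:nontrivial}.

We draw two consequences from Lemma~\ref{lem:primes}. For a subspace $Y$, let $r_t(Y)$ be the dimension of its projection to the cells in row $t$.

\begin{statement}\label{st:height}
Let $J_0\subseteq J\subseteq I$ and $Y=\{z_J:z\in W,\ z_{J_0}=0\}$. Then
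\[
 \log_\lambda H(Y(n))+\tfrac12\dim Y\ge c_0\sum_t r_t(Y).
\]
\end{statement}

\begin{proof}
Choose a set $\calB\subseteq J$ of coordinates forming a basis of the dual of $Y$, greedily in order of decreasing row. On $Y$, we then have
\[
 z_j=\sum_{i\in\calB,\ t_i\ge t_j}\mu_{ji}z_i .
\]
Adding a basis of the coordinates in $J_0$, and then further coordinates, extends $\calB$ to a basis of the dual of $W$. So each non-zero minor of $(\mu_{ji})$ is, up to sign, a quotient of Pl\"ucker coordinates of $W$. It is therefore a unit at every prime not dividing $\Omega$.

Let $b_t$ be the number of elements of $\calB$ in row $t$. For $t<K$, $p\in\calP_t$, $\tilde m\in Y(n)\cap(\Z^d)^J$ and $j$ in row $t$, we have
\[
 \tilde m_j=\sum_{t_i=t}\mu_{ji}\tilde m_i+\Theta_t^{-1}\sum_{t_i>t}\mu_{ji}B_{t+1}B_{t_i}^{-1}\tilde m_i ,
\]
where $B_{t+1}B_{t_i}^{-1}\in\GL_d(\Z_p)$. The last sum thus lies in $\Z_p^d\cap\Theta_t\Z_p^d$. This is a proper submodule of $\Z_p^d$, so some non-zero linear form modulo $p$ vanishes on it. The matrix $(\mu_{ji})$ with $t_j=t<t_i$ has rank at least $r_t(Y)-b_t$, over $\Q$ and hence modulo $p$. We obtain that many independent congruences modulo $p$ for $(\tilde m_i)_{i\in\calB}$.

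Also $r_K(Y)=b_K$. Hence the projection of $Y(n)\cap(\Z^d)^J$ to $(\Z^d)^{\calB}$ has index at least $\prod_t\lambda^{c_0(r_t(Y)-b_t)}$. This index is at most $H(Y(n))$, since projections do not increase volumes. As $\sum_tb_t=\dim Y$ and $c_0\le1/2$, the statement follows.
\end{proof}

\begin{statement}\label{st:edge}
Let $\ell=\lceil2dE/c_0\rceil$. On $W$, the edge $\varphi_t$ is not a linear combination of coordinates in rows at most $t-\ell$.
\end{statement}

\begin{proof}
Assume that it is; then $t\ge\ell$. Express $\varphi_t$ in a basis of those coordinates. As in the previous proof, the coefficients $\mu_i$ are integral at all primes not dividing $\Omega$. For $\tilde m\in W(n)\cap\Z^M$, we get $\varphi_t(\tilde m)=\sum_i\mu_iB_tB_{t_i}^{-1}\tilde m_i$.

Let $t-\ell\le t'<t$ and $p\in\calP_{t'}$. Then $\varphi_t(\tilde m)$ lies in $\Z_p^d\cap B_tB_{t'+1}^{-1}\Theta_{t'}\Z_p^d$, which is a proper submodule of $\Z_p^d$. So $\varphi_t(W(n)\cap\Z^M)$ has index at least $\lambda^{c_0\ell}\ge\lambda^{2dE}$ in $\Z^d$.

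Let $J=\{j,j'\}$ consist of the two cells of $\varphi_t$. Then $\dim W_J=2$, and the quotient norm on $W_J(n)/V_J(n)$ is $\|\varphi_t(\cdot)\|_2\,(1+\beta^{2(\kappa_{j'}-\kappa_j)})^{-1/2}$. Hence $\cov_n(J)\ge\lambda^{dE-o(1)}$, contradicting~\eqref{eq:cov}.
\end{proof}

We return to the proof of Lemma~\ref{lem:porous}. Clearing denominators in the matrices $\alpha_iB_{t_i}$ gives $H(V(n))\le\lambda^{C_0K}$, where $C_0\ge1$ depends only on $A$. Apply~\eqref{eq:cov} with $J=I$, then (H3), then Statement~\ref{st:height} with $Y=W$. This yields
\[
 c_0\sum_tr_t(W)\le C_0K+1\le2C_0K.
\]
Put $w_0=4C_0/(c_0\eta)$. The set $\calZ'$ of $t\in\calZ$ with $r_t(W)\le w_0$ has more than $\eta K/2$ elements. Let $t_1<t_2$ be its least and its greatest element. Let $J_0$ consist of all cells of $I$ in these two rows, so that $\dim W_{J_0}\le2w_0$. Let $J$ consist of $J_0$ and the cells of the edges $\varphi_t$, $t\in\calZ'$.

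\begin{statement}\label{st:hull}
We have
\[
 H(V_J(n))\le\lambda^{d(E+2\gamma)+2dw_0E+1+o(1)}\,H(W_{J_0}(n)).
\]
\end{statement}

\begin{proof}
Each of the rows $t_1$ and $t_2$ has a cell with column at least $2\Lambda K-E$, and a cell with column at most $-2\Lambda K+E$. We call these its \emph{upper} and \emph{lower} cell.

Let $G_J$ be the matrix obtained by stacking the blocks $\alpha_iB_{t_i}$, $i\in J$. Then $H(V_J(n))$ equals $\det(G_J^\top G_J)^{1/2}$ divided by the covolume of the lattice generated by the rows of $G_J$.

A block with $i\notin J_0$ is obtained from the block of the upper cell of row $t_1$ by left multiplication with a matrix of norm at most $\beta^{-\Lambda K+E}\lambda^{3\gamma K}\le1$. So the determinants for $J$ and $J_0$ differ by a factor $\Oh(1)$. The row lattice of $G_J$ is contained in $\beta^{-2\Lambda K}\sum_{t_1\le t\le t_2}\Gamma_t$. By the lower cells, the row lattice of $G_{J_0}$ contains
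\[
 \beta^{-2\Lambda K+E}D_h(n+t_1h)D_h(n+t_2h)(\Gamma_{t_1}+\Gamma_{t_2}).
\]
Lemma~\ref{lem:defect} therefore gives
\begin{equation}\label{eq:hull}
 H(V_J(n))\le\lambda^{d(E+2\gamma)+1+o(1)}H(V_{J_0}(n)).
\end{equation}

Next, let $\tilde m\in(\Z^d)^{J_0}$ and $\tilde x\in\R^d$ satisfy $|\tilde m_i-\alpha_iB_{t_i}\tilde x|<\beta^{-E}/3$ for all $i\in J_0$. We claim that $\tilde m\in V_{J_0}(n)$. Every edge of the two rows maps $\tilde m$ to an integer vector of norm less than $1$, hence to $0$. So there are $\zeta_1,\zeta_2\in\Q^d$ with $\tilde m_i=\alpha_iB_{t_k}\zeta_k$ for all $i$ in row $t_k$. The upper cells give
\[
 |\zeta_1-\zeta_2|\le2\lambda^{\gamma K}\beta^{-2\Lambda K+E}<1.
\]
The lower cells give $\zeta_k\in\beta^{2\Lambda K-E}B_{t_k}^{-1}\Z^d$. So $\zeta_1\neq\zeta_2$ would imply $|\zeta_1-\zeta_2|\ge\beta^{2\Lambda K-E}\lambda^{-4\gamma K}>1$. This proves the claim.

The integer points of $W_{J_0}(n)$ thus project to a lattice in $W_{J_0}(n)/V_{J_0}(n)$ whose non-zero vectors have length at least $\beta^{-E}/3$. Its rank is at most $2dw_0$. By Minkowski's theorem and (H3),
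\[
 H(W_{J_0}(n))\ge\lambda^{-2dw_0E-o(1)}H(V_{J_0}(n)).
\]
Together with~\eqref{eq:hull}, this is the statement.
\end{proof}

To finish the proof of Lemma~\ref{lem:porous}, let $Y=\{z_J:z\in W,\ z_{J_0}=0\}$. Then $Y(n)$ is the kernel of the projection $W_J(n)\to W_{J_0}(n)$, and $\dim Y\le\dim W_J-1$. By (H3) and~\eqref{eq:cov},
\begin{align*}
 H(Y(n))\,H(W_{J_0}(n))&\le H(W_J(n))\le\cov_n(J)\,H(V_J(n))\\
 &\le\lambda^{1/4-(\dim Y)/2}\,H(V_J(n)).
\end{align*}
Statements~\ref{st:height} and~\ref{st:hull} now show that $r_t(Y)\ge1$ for at most
\[
 c_0^{-1}\bigl(d(E+2\gamma)+2dw_0E+2\bigr)
\]
rows $t$.

For every other $t\in\calZ'$, the edge $\varphi_t$ vanishes on $Y$. On $W$, it therefore lies in the span of the coordinates in $J_0$, which has dimension at most $2w_0$. By Statement~\ref{st:edge}, edges $\varphi_t$ whose rows are at least $\ell$ apart are linearly independent on $W$. So there are at most $2w_0\ell$ such rows.

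In total, $\eta K/2<|\calZ'|\le CE$, where $C$ depends only on $A$, $\eps$ and $\eta$. As $K=QE$, this is false for $Q=\lceil2C/\eta\rceil$.
\end{proof}

\subsection{Iteration over the Scales}\label{sec:iteration}

We first prove the theorem for the whole solution vector. The weight of a vector is the sum of the weights of its coordinates.

\begin{lemma}\label{lem:vector}
Let $\boldsymbol y$ be a non-zero real solution of an irreducible, singular system, $0<\theta\le1$ and $\eps'>0$. For almost all $n$, every $\boldsymbol x\in\R^d$ with $|\boldsymbol x-\boldsymbol y(n)|\le\exp(-n^\theta)|\boldsymbol y(n)|$ has weight at least $n^{\theta-\eps'}$.
\end{lemma}

\begin{proof}
Let $0<\eps<\theta/5$. It suffices to obtain the lower bound $N^{\theta-5\eps}$ for all but $2\eps N$ integers $n\in[N,2N)$, for large $N$. Put $\eta=\eps^2/32$ and $S=10\Lambda$, and take $Q$ from Lemma~\ref{lem:porous}. Choose $E$ so large that $K\ge4/\eps^2$ and
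\[
 E/(4S)\ge K^{1-\eps}.
\]
Let $j_0\le j\le j_1$ be the integers with $N^\eps\le K^j\le N^{\theta-\eps}$. Write $\lambda_j$ and $\omega_j$ for the parameters of the scale $h_j=K^j$.

A \emph{block of level $j$} is a set of integers $[ah_j/8,(a+1)h_j/8)$ with $a\in\Z$. We use only the blocks of level $j_1$ contained in $[N,2N)$, and their sub-blocks. This omits $o(N)$ integers. A position $k\in\Z$ is \emph{active} for a block of level $j$ if, for some $n$ in the block, $q^{-k}\boldsymbol y(n)$ is not empty at $(h_j,n)$. In this case, every $n'$ in the block satisfies
\begin{equation}\label{eq:heredity}
 \dist(q^{-k}\boldsymbol y(n'),L_h(n'))>\lambda_j^{-3\gamma}\qquad(0\le h\le h_j/2).
\end{equation}
Indeed, $A_{n-n'}(n')$ has norm at most $\lambda_j^\gamma$ and maps $L_h(n')$ into $L_{h_j}(n)$.

Going down from level $j_1$, we assign to each block of level $j$ a non-empty set $\calK$ of active positions, any two of which are at least $S\omega_j$ apart. For a block of level $j_1$, take any $n$ in it and a single $k$ with
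\[
 \lambda_{j_1}^{-\gamma}/(2q)\le|q^{-k}\boldsymbol y(n)|<\lambda_{j_1}^{-\gamma}/2 .
\]
The nearest point of $L_{h_{j_1}}(n)$ is $0$, so $k$ is active.

Now let $\calK$ belong to a block of level $j>j_0$, and let $h$, $\lambda$, $\omega$ refer to level $j-1$. Take $n'$ in the block and $k\in\calK$, and put $y=q^{-k}\boldsymbol y(n')$. By~\eqref{eq:heredity}, the vector $y$ satisfies~\eqref{eq:nontrivial} at $(h,n')$. We define \emph{successors} of $k$, which are active for the block of level $j-1$ containing $n'$.
\begin{itemize}
\item If $y$ is not porous at $(h,n')$, there are $E$ consecutive $\kappa\in[-2\Lambda K,2\Lambda K]$ such that $q^{\kappa\omega}y$ is not empty. We select $\lfloor E/S\rfloor$ of the positions $k-\kappa\omega$, at least $S\omega$ apart.
\item If $y$ is porous, we select one position $k-i$ with $0\le i\le3\gamma K\omega$ such that $q^iy$ is not empty. Such an $i$ exists. Otherwise, the lattice points $v_i$ nearest to $q^iy$ satisfy $|v_{i+1}-qv_i|\le(q+1)\lambda^{-2\gamma}<\lambda^{-\gamma}$. Then $v_i=q^iv_0$ throughout, and $|y-v_0|\le\lambda^{-3\gamma K}$, contrary to~\eqref{eq:nontrivial}.
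\end{itemize}
All successors of $k$ are within $2\Lambda K\omega\le4\Lambda\omega_j$ of $k$. So successors of different elements of $\calK$ are at least $2\Lambda\omega_j\ge S\omega$ apart. To each block of level $j-1$, we assign the set of all successors for an $n'$ in it which makes this set largest.

The size of the assigned sets never decreases. Call $n'$ \emph{weak at level $j$} if $y$ is porous for more than half of the $k\in\calK$. If $n'$ is not weak, passing to its block of level $j-1$ multiplies the size by at least $E/(4S)\ge K^{1-\eps}$.

We count the weak integers. A residue class modulo $h$ meets a block of level $j$ in $K/8$ integers. If the first of them has the property in Lemma~\ref{lem:porous}, then each $k$ gives a porous vector for at most $\eta K$ of them. So at most $2\eta K$ of them are weak. By Lemmas~\ref{lem:defect} and~\ref{lem:porous}, the number of pairs $(n',j)$ with $n'$ weak at level $j$ is therefore at most
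\[
 (16\eta+1/K)(j_1-j_0)N+\Oh(N)\le\eps^2(j_1-j_0)N.
\]
Hence all but $2\eps N$ integers $n\in[N,2N)$ lie in our blocks and are weak at no more than $\eps(j_1-j_0)$ levels. For such an $n$, the set assigned to its block of level $j_0$ has size
\[
 |\calK|\ge K^{(1-\eps)^2(j_1-j_0)}\ge N^{\theta-5\eps}.
\]

Each $k\in\calK$ is within $\Oh(\omega_{j_1})$ of the initial position. So
\[
 q^{-k}|\boldsymbol y(n)|\le\lambda_{j_1}^{\Oh(1)}=\exp(o(N^\theta)).
\]
For $\boldsymbol x$ as in the lemma, \eqref{eq:heredity} with $h=0$ thus gives
\[
 \dist(q^{-k}\boldsymbol x,\Z^d)>\lambda_{j_0}^{-3\gamma}/2 .
\]
Suppose that the coordinates of $\boldsymbol x$ are written with at most $N$ summands $\pm q^i$ in total. If no exponent $i$ were in $[k-4\gamma\omega_{j_0},k)$, this distance would be at most $N\lambda_{j_0}^{-4\gamma}$, which is too small. These intervals are disjoint for different $k\in\calK$. So the weight of $\boldsymbol x$ is at least $\min(N,|\calK|)\ge N^{\theta-5\eps}$.
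\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Suppose that the set $\mathcal E$ of $n$ violating the assertion has positive upper density. Szemer\'edi's theorem~\cite{Szemeredi} states that a subset of fixed positive density of a sufficiently long interval contains an arithmetic progression of length $d$. Cut the positive integers into intervals of a large fixed length, apply the theorem in those where $\mathcal E$ is dense, and use the pigeonhole principle on the common difference. We obtain an $m\ge1$ such that
\[
 n,\ n+m,\ \dots,\ n+(d-1)m\in\mathcal E
\]
for a set of $n$ of positive upper density.

Let $c$ be the unit row vector with $y_n=c\,\boldsymbol y(n)$. By strong irreducibility, the matrix $G$ with rows $c,\sigma^mc,\dots,\sigma^{(d-1)m}c$ is invertible. The vector
\[
 G(n)\boldsymbol y(n)=(y_n,y_{n+m},\dots,y_{n+(d-1)m})^\top
\]
is a non-zero solution of the system with matrix $G(\tau+1)A(\tau)G(\tau)^{-1}$. This system is irreducible. It is also singular, because $G$ is defined and invertible at $\xi+a+1$ and at $\xi-a$ for large $a$.

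For the integers $n$ found above, this vector is approximated with relative error at most $\exp(-n^\theta)$ by a vector of weight $\Oh(n^{\theta-\eps})$. This contradicts Lemma~\ref{lem:vector} with $\eps'=\eps/2$.
\end{proof}

\section{Admissible Sequences --- Proof of Theorem~\ref{thm:admissible}}\label{sec:admissible}

Write $\Pi_a(\tau)=A_{2a+1}(\tau-a)$. For fixed $\xi$ and large $a$, increasing $a$ multiplies $\Pi_a$ by matrices which are defined and invertible at $\xi$. So if the system is not singular, then $\Pi_a^{-1}$ is regular at each given $\xi$ for large $a$. This implies
\begin{equation}\label{eq:orders}
 \sum_{m\in\Z}\operatorname{ord}_{\xi+m}\det A\le0\qquad\text{for all }\xi\in\Qbar.
\end{equation}

\begin{proof}[Proof of the first part]
Here $d=1$. Assume that the system is not singular. Group the irreducible factors of $A$ into classes modulo integer shifts. By~\eqref{eq:orders}, we can write
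\[
 A(\tau)=\rho\,\frac{F(\tau+1)}{F(\tau)G(\tau)}
\]
with $\rho\in\Q$, $F\in\Q(\tau)$ and a monic polynomial $G$. If $G$ were not constant, the non-zero integers $u_n$ would tend to $0$. So $G=1$, and $u_n$ is a constant multiple of $F(n)\rho^n$.
\end{proof}

\begin{proof}[Proof of the second part]
Assume that the system is not singular. The function $\det A$ has a finite non-zero limit at infinity, so it has as many zeros as poles. Hence equality holds in~\eqref{eq:orders}, and $\Pi_a$ is defined and invertible at each given $\xi$ for large $a$.

Let $\mathcal M$ be the set of $c\in\Qbar(\tau)^{1\times d}$ such that, for each $\xi$, the vector $c(\tau)A_a(\tau-a)$ is regular at $\xi$ for large $a$. It is stable under $\sigma$, because
\[
 (\sigma c)(\tau)A_a(\tau-a)=c(\tau+1)A_{a+1}(\tau-a).
\]
If $f$ has no zero among $\xi-1,\xi-2,\dots$, then $A_a(\tau-a)$ is defined and invertible at $\xi$. By the previous paragraph, the same holds for large $a$ if $f$ has no zero among $\xi,\xi+1,\dots$. Only finitely many $\xi$ remain, and at each of them the condition on $c$ is independent of $a$ for large $a$. So there is a non-zero polynomial $F$ with
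\[
 F\,\Qbar[\tau]^{1\times d}\subseteq\mathcal M\subseteq F^{-1}\Qbar[\tau]^{1\times d}.
\]
The elements of $\mathcal M$ which grow at most like $F$ at infinity form a non-zero $\Qbar$-vector space of finite dimension. It is $\sigma$-stable, as $A$ is bounded at infinity. An eigenvector of $\sigma$ in this space spans a $\sigma$-stable line. Since $d\ge2$, this contradicts irreducibility.
\end{proof}

\begin{proof}[Proof of the third part]
The vector $(u_{n-1},u_n)^\top$ solves the system with
\[
 A=\begin{pmatrix}0&1\\-p_0/p_2&-p_1/p_2\end{pmatrix}.
\]
The limit of $A$ at infinity is invertible, and its eigenvalues are the two roots $\rho_1,\rho_2$. By the second part, it suffices to prove strong irreducibility.

A $\sigma^m$-stable line annihilates a column vector $v\ne0$ with $A_m(\tau)v(\tau)=r(\tau)v(\tau+m)$ for some $r\in\Qbar(\tau)$. Letting $\tau\to\infty$ shows that $r(\infty)=\rho^m$ for one of the roots $\rho$. The vector $\tilde v(\tau)=A(\tau-1)v(\tau-1)$ satisfies the same equation with $r(\tau-1)$ in place of $r(\tau)$. So $\delta=\det(v,\tilde v)$ satisfies
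\[
 \delta(\tau)\det A_m(\tau)=r(\tau)r(\tau-1)\delta(\tau+m).
\]
If $\delta\ne0$, this gives $(\rho_1\rho_2)^m=\rho^{2m}$, contrary to $|\rho_1|\ne|\rho_2|$. Hence $\tilde v$ is proportional to $v$, and we may take $m=1$.

Normalize $v=(v_1,v_2)^\top$ to have coprime polynomial entries. Outside $\Z$, the matrix $A$ is defined and invertible. So all zeros and poles of $r$ are integers. The first row of $Av=r\,v(\tau+1)$ shows that $v_1\neq0$ and that
\[
 F(\tau):=\frac{v_2(\tau)}{v_1(\tau)}=r(\tau)\frac{v_1(\tau+1)}{v_1(\tau)}=\rho\Bigl(1+\frac l\tau+\Oh(\tau^{-2})\Bigr)
\]
with an integer $l$. The second row gives
\[
 p_2(\tau)F(\tau)F(\tau+1)+p_1(\tau)F(\tau)+p_0(\tau)=0.
\]
The coefficient of $\tau^{k-1}$ in this identity shows that the quotient in~\eqref{eq:exponent} equals $-l$, a contradiction.
\end{proof}

\section{Output Sum --- Proof of Theorem~\ref{thm:transducer}}\label{sec:transducer}

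In this section, the $\Oh$-constants may depend on $\T$ and on the sequence.

\begin{proof}[Proof of Theorem~\ref{thm:transducer}]
Let $p\ge1$ be a common multiple of the lengths of the simple cycles with output $0$. On input $m$, the transducer uses $\Oh(\T(m))$ transitions with positive output. Between two of them, it visits each strongly connected component of the digraph with output $0$ at most once. Since $\T$ is thin, the input read inside such a component has period $p$.

So the expansion of $m$ is a concatenation of $\Oh(\T(m)+1)$ words with period $p$, where single digits count as such words. Multiplying the value of one such word by $q^p-1$ cancels all but at most $2p$ of its digits. Hence
\[
 \wt\bigl((q^p-1)m\bigr)=\Oh(\T(m)+1).
\]
The sequence $((q^p-1)u_n)$ is admissible, so Theorem~\ref{thm:weight} gives the lower bound.

By~\eqref{eq:system}, the integer $u_n$ has $\Oh(n\log n)$ digits, which gives the upper bound. The formula for the mean follows from the two bounds and the non-negativity of $\T$.
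\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} N.~L. Bassily and I.~K\'atai, \emph{Distribution of the values of $q$-additive functions on polynomial sequences}, Acta Math. Hungar. \textbf{68} (1995), 353--361.

\bibitem{Cassels} J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{CLRZ} J.~Cilleruelo, F.~Luca, J.~Ru\'e, and A.~Zumalac\'arregui, \emph{On the sum of digits of some sequences of integers}, Cent. Eur. J. Math. \textbf{11} (2013), 188--195.

\bibitem{Delange} H.~Delange, \emph{Sur la fonction sommatoire de la fonction ``somme des chiffres''}, Enseign. Math. (2) \textbf{21} (1975), 31--47.

\bibitem{HKP} C.~Heuberger, S.~Kropf, and H.~Prodinger, \emph{Output sum of transducers: Limiting distribution and periodic fluctuation}, arXiv:1502.01412, 2015.

\bibitem{vanHoeij} M.~van Hoeij, \emph{Finite singularities and hypergeometric solutions of linear recurrence equations}, J. Pure Appl. Algebra \textbf{139} (1999), 109--131.

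\bibitem{KL} A.~Knopfmacher and F.~Luca, \emph{Digit sums of binomial sums}, J. Number Theory \textbf{132} (2012), 324--331.

\bibitem{Luca} F.~Luca, \emph{The number of non-zero digits of $n!$}, Canad. Math. Bull. \textbf{45} (2002), 115--118.

\bibitem{LS10} F.~Luca and I.~E. Shparlinski, \emph{On the $g$-ary expansions of Ap\'ery, Motzkin, Schr\"oder and other combinatorial numbers}, Ann. Comb. \textbf{14} (2010), 507--524.

\bibitem{LS11} F.~Luca and I.~E. Shparlinski, \emph{On the $g$-ary expansions of middle binomial coefficients and Catalan numbers}, Rocky Mountain J. Math. \textbf{41} (2011), 1291--1301.

\bibitem{Radcliffe} D.~G. Radcliffe, \emph{Elementary bounds on digital sums of powers, factorials, and LCMs}, arXiv:2511.15850, 2025.

\bibitem{Sanna} C.~Sanna, \emph{On the sum of digits of the factorial}, J. Number Theory \textbf{147} (2015), 836--841.

\bibitem{Schmidt} W.~M. Schmidt, \emph{On heights of algebraic subspaces and diophantine approximations}, Ann. of Math. (2) \textbf{85} (1967), 430--472.

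\bibitem{Shidlovskii} A.~B. Shidlovskii, \emph{Transcendental numbers}, de Gruyter, 1989.

\bibitem{Stewart} C.~L. Stewart, \emph{On the representation of an integer in two different bases}, J. Reine Angew. Math. \textbf{319} (1980), 63--72.

\bibitem{Szemeredi} E.~Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. \textbf{27} (1975), 199--245.

\end{thebibliography}

\end{document}
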